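\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[centering]{geometry}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\db}{\bar\partial}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
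\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Bondal's conjecture in dimension at most eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the degeneracy loci of Poisson structures on Fano manifolds. Bondal's conjecture predicts that the locus where the rank is at most $2k$ has dimension at least $2k+1$. We prove this for Fano manifolds of any dimension $n$ when $n-2k\leq 6$, and we prove the whole conjecture when $n\leq 8$. We first show that a counterexample would contain a subvariety carrying a foliation with torsion canonical class and very small singular set. We then compare the algebraic and transcendental parts of this foliation along the singular set, and use the normal Poisson structure to exclude such subvarieties in codimension at most two. We end with an example showing where the method stops.
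\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Poisson structure} on a complex manifold $X$ is a bivector field $\sigma\in H^0(X,\wedge^2T_X)$ whose bracket $\{f,g\}=\sigma(df,dg)$ satisfies the Jacobi identity. Its \emph{degeneracy loci} are the closed subsets
\[
D_{2k}(\sigma)=\{x\in X\mid \rank\sigma_x\leq 2k\}.
\]
For a bivector field on an $n$-fold, the expected codimension of $D_{2k}$ is $\binom{n-2k}{2}$. Bondal predicted that on a Fano manifold the Jacobi identity makes these loci much larger.

\begin{conj}[\cite{Bon93}]\label{c.Bondal}
Let $\sigma$ be a Poisson structure on an $n$-dimensional Fano manifold. If $0\leq 2k<n$, then $D_{2k}(\sigma)$ has an irreducible component of dimension at least $2k+1$.
\end{conj}

The case where $2k+2$ is the generic rank follows from Bott's vanishing theorem, as shown by Polishchuk \cite{Pol97} and Beauville \cite{Bea11}. Gualtieri and Pym \cite{GP13} settled the case $n-2k=4$, and Druel, Pereira, Pym and Touzet \cite{DPPT26} recently settled the case $n-2k=5$. Together these results give the conjecture for $n-2k\leq 5$, and hence in dimension at most five. See also \cite{Aza26} for a related result. Our first theorem adds three more dimensions.

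\begin{thm}\label{t.eight}
Conjecture \ref{c.Bondal} holds for all Fano manifolds of dimension at most eight.
\end{thm}

In arbitrary dimension we obtain the following statement. For even $n$ it covers the three largest degeneracy loci.

\begin{thm}\label{t.corank}
Let $\sigma$ be a Poisson structure on an $n$-dimensional Fano manifold and let $k\geq 0$. If $0<n-2k\leq 6$, then $D_{2k}(\sigma)$ has an irreducible component of dimension at least $2k+1$.
\end{thm}

Neither theorem makes any assumption on the Picard number, on the generic rank, or on the singularities of the degeneracy loci. We do not prove Conjecture \ref{c.Bondal} in general: in dimension nine the cases $k=0,1$ are not covered.

Both theorems come from a restriction on the subvarieties that a counterexample must contain. Call a Zariski closed subset of $X$ \emph{invariant} if it is preserved by all local Hamiltonian and modular vector fields (see Section \ref{s.modular}).

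\begin{defn}\label{d.exceptional}
An irreducible invariant subvariety $Y\subset X$ is exceptional of rank $2r$ if $\sigma$ has generic rank $2r>0$ along $Y$ and every invariant closed subset properly contained in $Y$ has dimension at most $2r-2$.
\end{defn}

If the conjecture fails for $k$, then there is an exceptional subvariety of rank greater than $2k$ (Lemma \ref{l.reduction}). Our main technical result is the following.

\begin{thm}\label{t.exceptional}
Let $Y$ be an exceptional subvariety of rank $2r$ in an $n$-dimensional Poisson Fano manifold. Then $r\geq 2$ and $2r+2\leq \dim Y\leq n-3$.
\end{thm}

The inequality $\dim Y\geq 2r+2$ is essentially contained in \cite{GP13,DPPT26}. Gualtieri and Pym show that the modular vector fields cannot be tangent to the symplectic leaves of $Y$, so they enlarge the symplectic foliation to a foliation $\sG$ of rank $2r+1$. Druel, Pereira, Pym and Touzet show that the symplectic foliation of $Y$ has no invariant transverse measure, and they observe that one exists if $\dim Y=2r+1$. When $\dim Y$ is larger, the leaves of $\sG$ may be transcendental and no such measure is given.

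We deal with this by separating $\sG$ into its algebraic and transcendental parts and working on a general leaf $P$ of the algebraic part, a method used for Fano foliations in \cite{AD19,Liu23}. If the closure of $P$ avoids the singular set $S$ of $\sG$, we construct an invariant measure by $L^2$ estimates. If it meets $S$, Hodge theory forces the intersection to be large. We then show that this intersection moves along every transcendental direction, which makes $S$ too large. This last step requires the leaves to be contained in sufficiently large formal submanifolds of $X$, and in codimension two we find these from the normal Poisson structure.

Section \ref{s.Poisson} contains the basic properties of exceptional subvarieties. Section \ref{s.foliations} proves the results on foliations that we need, none of which involves a Poisson structure. In Section \ref{s.bounding} we apply them to obtain a criterion excluding exceptional subvarieties. Theorems \ref{t.eight}, \ref{t.corank} and \ref{t.exceptional} are proved in Section \ref{s.proofs}. Section \ref{s.examples} contains two examples and a question.

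\section{Poisson subvarieties of Fano manifolds}\label{s.Poisson}

All varieties are complex. We follow \cite{Laz04} for log canonical thresholds and non-klt loci. Except in Section \ref{s.foliations}, $(X,\sigma)$ is a Poisson Fano manifold of dimension $n$. We put $L=\omega_X^{-1}$ and fix a smooth Hermitian metric on $L$ whose curvature $\eta$ is a K\"ahler form.

\subsection{Modular vector fields}\label{s.modular}

Write $H_f=\{f,\cdot\}$. A local generator $\ell$ of $L$ is dual to a volume form $\mu$, and the \emph{modular vector field} $Z_\ell$ is defined by $Z_\ell(f)=\operatorname{div}_\mu H_f$. It preserves $\sigma$, and
\begin{equation}\label{e.modular}
Z_{g\ell}=Z_\ell+H_{\log g}
\end{equation}
for every unit $g$, see \cite{Pol97,Wei97}. By \emph{the flows} we mean the local flows of the fields $H_f$ and $Z_\ell$. They are Poisson automorphisms, so they send modular vector fields to modular vector fields. The loci $D_{2k}(\sigma)$ are invariant. So are intersections, irreducible components and singular loci of invariant subsets.

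Given a smooth metric on $L$, put $\varphi=-\log|\ell|^2$. In local coordinates $x_a$, set
\begin{equation}\label{e.xi}
\xi=Z_\ell+\sum_a\frac{\partial\varphi}{\partial x_a}H_{x_a},\qquad
e_a=\db\Big(\frac{\partial\varphi}{\partial x_a}\Big).
\end{equation}
By \eqref{e.modular}, $\xi$ is a global smooth vector field of type $(1,0)$. We have $\db\xi=\sum e_a\otimes H_{x_a}$, and the curvature of the metric is $i\sum dx_a\wedge e_a$. The same formulas apply on the smooth locus of an invariant subvariety.

\subsection{Exceptional subvarieties}

\begin{lem}\label{l.reduction}
Let $0\leq 2k<n$ and suppose that $D_{2k}(\sigma)$ has no component of dimension at least $2k+1$. Then $X$ contains an exceptional subvariety of rank $2r\geq 2k+2$.
\end{lem}

\begin{proof}
Choose $Y$ minimal among the irreducible invariant subvarieties of dimension at least $2k+1$, of which $X$ is one. It is not contained in $D_{2k}(\sigma)$, so its generic rank $2r$ is at least $2k+2$. Its proper invariant closed subsets have dimension at most $2k\leq 2r-2$.
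\end{proof}

For an exceptional subvariety $Y$ of rank $2r$ we always write
\[
S=Y\cap D_{2r-2}(\sigma),\qquad U=Y\setminus S.
\]
Then $\dim S\leq 2r-2$. An invariant subset meeting $U$ has dimension at least $2r$. It follows that $U$ is smooth and that
\begin{equation}\label{e.minimal}
\text{a Zariski closed subset of $U$ preserved by the flows is $\emptyset$ or $U$.}
\end{equation}
Let $\sF\subset T_U$ be the symplectic foliation. It is regular of rank $2r$, and we denote its leafwise symplectic form by $\omega$. Put $\sN=T_U/\sF$. A local section of $\sN$ is a \emph{transverse field} if it comes from a vector field on the local leaf space. By \eqref{e.modular}, the fields $Z_\ell$ define a global transverse field $\chi\in H^0(U,\sN)$, which is preserved by the flows. This is the modular residue of \cite{GP13}, and the next lemma is due to Gualtieri and Pym.

\begin{lem}\label{l.residue}
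The transverse field $\chi$ has no zeros.
\end{lem}

\begin{proof}
Otherwise $\chi=0$ by \eqref{e.minimal}. Then $Z_\ell\in\sF$, and by \eqref{e.modular} the forms $\iota_{Z_\ell}\omega$ define a partial connection on $L|_U$ along $\sF$. So $c_1(L)\in H^1(U,\Omega^1_U)$ comes from $H^1(U,\sN^*)$, and $c_1(L)^{q+1}=0$ for $q=\rank\sN$. But $\codim_YS\geq q+2$, so $U$ contains a smooth projective variety of dimension $q+1$. This contradicts the ampleness of $L$.
\end{proof}

\begin{defn}
Let $j\geq 1$. An admissible foliation of rank $2r+j$ is an algebraic subbundle $\sF\subset\sG\subset T_U$ such that $\sG/\sF$ has local holomorphic frames $\chi_1=\chi,\chi_2,\dots,\chi_j$ of commuting transverse fields, with $\chi_1\wedge\dots\wedge\chi_j$ globally defined up to sign.
\end{defn}

By Lemma \ref{l.residue} there is an admissible foliation $\sG_1$ of rank $2r+1$. For an admissible $\sG$, let $\Psi$ be the leafwise $j$-form dual to $\chi_1\wedge\dots\wedge\chi_j$. It is closed and defined up to sign. The product $\Psi\wedge\omega$ is a well-defined leafwise form on $\sG$, again up to sign, and $\Psi\wedge\omega^r$ generates $K_\sG=\det\sG^*$. Thus $K_\sG^{\otimes 2}\cong\sO_U$. Likewise $K_\sF\cong\sO_U$.

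\subsection{An exhaustion of the regular locus}\label{s.exhaustion}

Put $d=2r-2$. For $m\gg0$, choose sections $u=(u_0,\dots,u_d)$ of $L^m|_Y$ with no common zero on $S$. Choose also sections $v=(v_0,\dots,v_l)$ of $L^m|_Y$ which have common zero set $S$ and define an immersion of $U$. Set
\[
\rho=\log\big(|v|^2/|u|^2\big),\qquad U_c=\{\rho\geq c\}.
\]
The sets $U_c$ are compact and exhaust $U$ as $c\to-\infty$. Let $\widetilde{\max}$ be a regularised maximum which equals the maximum when its arguments differ by at least $1$. The weight
\[
\tfrac1m\,\widetilde{\max}\big(\log|v|^2,\ \log|u|^2+c-1\big)
\]
defines a smooth metric $h_c$ on $L|_U$ with semipositive curvature $\eta_c$. This form is positive on $U_c$. Outside $U_{c-2}$ it is pulled back from $\bP^d$, so $\eta_c^{2r-1}$ is supported in $U_{c-2}$.

The following maximum principle is a leafwise form of the usual pseudoconcavity argument, see \cite{AG62}.

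\begin{lem}\label{l.mass}
Let $\sG$ be a regular foliation of rank $p\geq 2r$ on $U$, let $E$ be a Hermitian line bundle on $U$ and let $c<0$. There is a constant $C$ such that
\[
\int_{M\cap U_c}|s|^{2\theta}\eta^p\leq C\int_{M\cap U_0}|s|^{2\theta}\eta^p
\]
for every leaf $M$, every holomorphic section $s$ of $E|_M$ and every $0<\theta\leq1$.
\end{lem}

\begin{proof}
Let $y$ be a point with $\rho(y)=b\in\mathbb{R}$, say with $u_0(y)\neq0$, and put $w=v/u_0$. Consider the $d+1$ equations
\[
[u]=[u(y)],\qquad \langle w-w(y),w(y)\rangle=0.
\]
They cut out a germ of positive dimension in the plaque through $y$. On this germ $|w|^2=|w(y)|^2+|w-w(y)|^2$, so $\rho>b$ away from $y$. Hence there is a holomorphic disc in the plaque, centred at $y$, with $\rho>b$ on its boundary.

Translate this disc in the coordinates of a foliation chart. On each plaque $|s|^{2\theta}$ is comparable to a plurisubharmonic function, with uniform constants. Integrating the submean inequality over the translates and summing over the plaques of $M$, we obtain
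\[
\int_{M\cap O}|s|^{2\theta}\eta^p\leq C\int_{M\cap U_{b+\delta}}|s|^{2\theta}\eta^p,
\]
where the neighbourhood $O$ of $y$ and the constants $C,\delta>0$ do not depend on $M,s,\theta$. As $\{\rho=b\}$ is compact, after changing the constants we may replace $O$ by $U_{b-\delta}$. We conclude by covering $[c,0]$ with finitely many intervals $(b-\delta,b+\delta)$.
\end{proof}

\section{Foliations}\label{s.foliations}

In this section $Y$ is an irreducible subvariety of an $n$-dimensional projective manifold $X$, $U\subset Y$ is a smooth dense open subset with complement $S$, and $\sG\subset T_U$ is a regular algebraic foliation of rank $p$.

\subsection{The algebraic part}

By \cite[Lemma 2.4]{LPT18} there are a projective manifold $B$, a dominant rational map $\pi\colon Y\dashrightarrow B$ with irreducible general fibres, and a foliation $\sQ$ on $B$, possibly of rank zero, with the following properties. First, $\sG=\pi^{-1}\sQ$. Second, $\sQ$ is \emph{purely transcendental}: no algebraic subvariety of positive dimension through a very general point of $B$ is tangent to $\sQ$. Let $\Gamma\subset B\times Y$ be the graph of $\pi$ and let $P_b\subset Y$ be its fibre over $b$. For general $b$ we call $P_b$ a \emph{general algebraic leaf}. We have $p=\dim P_b+\rank\sQ$.

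\begin{lem}\label{l.proper}
If a general algebraic leaf is contained in $U$, then $\pi$ restricts to a smooth proper morphism from an open subset of $U$ onto a dense open subset $B^\circ\subset B$.
\end{lem}

\begin{proof}
It is enough to show that $\pi$ is defined along $P_b$ for very general $b$. Suppose that it is undefined at $y\in P_b$. By Zariski's main theorem there is an irreducible curve $C\subset B$ through $b$ with $y\in P_{b'}$ for all $b'\in C$. For general $b'\in C$, the variety $P_{b'}$ is irreducible, contained in $U$ and tangent to $\sG$. So all these varieties lie in the leaf through $y$. Then $C$ is tangent to $\sQ$, a contradiction.
\end{proof}

\subsection{Isolating a point of a transcendental leaf}

The next lemma is the argument of Angehrn and Siu \cite{AS95}, carried out on a leaf. Transcendence makes each of its steps arbitrarily cheap.

\begin{lem}\label{l.isolate}
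Suppose that $\sQ\neq0$. Let $A$ be an ample divisor on $B$, let $B^\circ\subset B$ be dense and open, and let $\varepsilon>0$. There are a plaque $N\subset B^\circ$ of $\sQ$ and an effective $\bQ$-divisor $\Delta\sim_\bQ\varepsilon'A$, with $\varepsilon'\leq\varepsilon$ and $N\not\subset\operatorname{Supp}\Delta$, such that $\Nklt(N,\Delta|_N)$ is a single point.
\end{lem}

\begin{proof}
Put $e=\rank\sQ$. Shrink $B^\circ$ so that $\sQ$ is regular on it and has a frame of commuting algebraic vector fields. Let $\Xi\subset B$ be a countable union of proper subvarieties containing all subvarieties of positive dimension tangent to $\sQ$. Fix a plaque $N$ through a point outside $\Xi$. We shrink $N$ freely.

For any effective $\bQ$-divisor $\Delta$, let $W(\Delta)\subset B^\circ$ be the set of points at which the restriction of $\Delta$ to the local leaf is not klt, or is undefined. This set is Zariski closed. Indeed, the Taylor coefficients along the leaves of a local equation $f$ are regular functions. The thresholds $\lct(f,\fm^k)$ of the truncations are therefore lower semicontinuous in the Zariski topology, and they converge uniformly because
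\[
\lct(f)\leq\lct(f,\fm^k)\leq\lct(f)+e/k.
\]

Let $V\subset N$ be a connected submanifold of dimension $v>0$ and let $b\in V\setminus\Xi$. The Zariski closure $\overline V$ has dimension greater than $v$, since otherwise it would be tangent to $\sQ$. Thus $h^0(\overline V,mA)$ grows faster than $m^v$, while vanishing to order $O(m)$ at $b$ along $V$ imposes $O(m^v)$ conditions. A non-zero section on $\overline V$ is non-zero on $V$, and it extends to $B$ for $m\gg0$. Taking a general extension and using Bertini's theorem, we obtain, for any small rational $\delta>0$, an effective $D\sim_\bQ\delta A$ such that
\begin{equation}\label{e.D}
V\not\subset\operatorname{Supp}D,\qquad \mult_b(D|_V)>v,\qquad \Nklt(N,D|_N)\subset\overline V.
\end{equation}

Taking $V=N$ gives a first divisor $\Delta$ whose restriction to $N$ is not klt at some point $b\notin\Xi$. Suppose that its non-klt locus has dimension $v>0$ at $b$. Move $b$ to a very general point of a component $V$ of dimension $v$ through $b$, and multiply $\Delta$ by the log canonical threshold there. Then $b\notin\Xi$, and near $b$ the pair $(N,\Delta|_N)$ is log canonical with smooth non-klt locus $V$. Since $W(\Delta)$ is Zariski closed, $\overline V\cap N=V$ near $b$.

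Choose $D$ as in \eqref{e.D}. On a log resolution there is a log canonical place dominating $V$ and smooth over $b$. By inversion of adjunction on this divisor, $(N,(\Delta+D)|_N)$ is not log canonical at $b$, as in \cite[\S 10.4]{Laz04}. Hence $\Delta'=(1-\tau)\Delta+D$ is not klt on $N$ at $b$ for small rational $\tau>0$. Near $b$ its non-klt locus lies in $V\cap\operatorname{Supp}D$, again by Bertini's theorem, so it has dimension less than $v$. The process ends after at most $e$ steps, and we take $\delta\leq\varepsilon/e$.
\end{proof}

\subsection{Closures of leaves near the singular set}

\begin{defn}
A thickening of $\sG$ of dimension $p'$ is a family of smooth formal subschemes $\widehat V_y\subset\widehat X_y$ of dimension $p'$, for $y\in U$, such that
\begin{enumerate}
\item $\widehat V_y$ contains the formal leaf of $\sG$ at $y$;
\item the jets of $\widehat V_y$ of each order depend holomorphically on $y$;
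\item the tangent spaces $T_y\widehat V_y$ form an algebraic subbundle $\sP\subset T_X|_U$, and $\sP_y\cap T_yU=\sG_y$ for all $y$.
\end{enumerate}
\end{defn}

The formal leaves themselves form a thickening of dimension $p$. We need Gabrielov's rank theorem in the following form.

\begin{thm}[\cite{Gab73}, see also \cite{BCR21}]\label{t.Gabrielov}
Let $\nu\colon(\bC^p,0)\to(\bC^n,0)$ be a holomorphic germ of generic rank $p$. Suppose that the image of $\nu^*\colon\bC[[x_1,\dots,x_n]]\to\bC[[a_1,\dots,a_p]]$ has Krull dimension $p$. Then $\nu$ factors through an irreducible analytic germ of dimension $p$.
\end{thm}

The proof of the next lemma combines the formal graph of a foliation, as used in \cite{BM16,Bos01}, with a finiteness argument of the kind used by Faltings \cite{Fal80}.

\begin{lem}\label{l.closure}
Suppose that $\sG$ has a thickening of dimension $p'\geq\codim_XY+\dim S+2$. Let $o\in S$, and let $\nu\colon(\bC^p,0)\to(Y,o)$ be a holomorphic germ of generic rank $p$ which generically maps into $U$ and is tangent to $\sG$. Then $\nu$ factors through an irreducible analytic germ of dimension $p$.
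\end{lem}

\begin{proof}
Replace $X$ by an affine neighbourhood of $o$ with \'etale coordinates $x=(x_1,\dots,x_n)$ vanishing at $o$. Let $A$ be the analytic local ring of $Y$ at $o$ and let $\zeta=(\zeta_1,\dots,\zeta_n)$ be variables. Define $I_k\subset A[[\zeta]]$ to be the ideal of series $F$ such that $F(y,x-x(y))$ vanishes to order at least $k$ on $\widehat V_y$ for all $y\in U$ near $o$. This condition involves only finitely many coefficients of $F$. We have $I_kI_l\subset I_{k+l}$ and $(\zeta)\subset I_1$. Put $I=\bigcap_k I_k$.

Let $\mathbf P\subset Y\times\bC^n$ be the total space of $\sP$. Taking leading terms embeds $I_k/I_{k+1}$ in the space of holomorphic functions on $\mathbf P$, defined over a neighbourhood of $o$, which are homogeneous of degree $k$. The closure $\overline{\mathbf P}$ has dimension $\dim Y+p'$, and its boundary lies in $S\times\bC^n$. By hypothesis this boundary has codimension at least two. So the functions extend to the normalisation of $\overline{\mathbf P}$, which is finite over $Y\times\bC^n$. Consequently $\bigoplus I_k/I_{k+1}$ is a finite $A[\zeta]$-module, generated in degrees at most $k_0$, say. Successive approximation gives
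\[
I_k\subset(\zeta)^{k-k_0}+I\qquad(k\geq k_0).
\]
Let $\Lambda=\sum\Lambda_i\zeta_i$, with $\Lambda_i$ regular on $Y$, be a linear form vanishing on $\mathbf P$. Then $\Lambda\in I_2$, so $\Lambda^m\in I_{2m}$. For $m=k_0+1$ we obtain
\begin{equation}\label{e.F}
F\in I\quad\text{with}\quad F\equiv\Lambda^m \pmod{(\zeta)^{m+1}}.
\end{equation}

Let $R\subset\bC[[a]]$ be the image of $\bC[[x]]$ under $\nu^*$. It is a complete local domain. The series
\[
F\big(\nu(a),\,x(\nu(a'))-x(\nu(a))\big)\in\bC[[a,a']]
\]
is zero. Indeed, its coefficients as a series in $a'-a$ are holomorphic germs in $a$, and they vanish where $\nu(a)\in U$ because $\widehat V_{\nu(a)}$ contains the formal leaf. By Chevalley's lemma $R$ carries the topology induced from $\bC[[a]]$, so $R\widehat\otimes R\to\bC[[a,a']]$ is injective. The identity therefore holds in $R\widehat\otimes R$.

Let $\delta$ be a $\bC$-derivation of $R$, and apply the homomorphism
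\[
R\widehat\otimes R\longrightarrow R[[t]],\qquad f\otimes g\longmapsto f\exp(t\delta)(g).
\]
By \eqref{e.F} the coefficient of $t^m$ is $(\sum\Lambda_i\delta x_i)^m$. Hence $\sum\Lambda_i\delta x_i=0$. The vector $(\delta x_i)$ is also annihilated by the differentials of the equations of $Y$. At points of $U$ these two sets of linear equations define $\sP\cap T_U=\sG$, so they have rank $n-p$ over the fraction field of $R$. Thus the module of derivations of $R$ has rank at most $p$. In characteristic zero this rank is $\dim R$. Since $\nu$ has generic rank $p$, we get $\dim R=p$, and Theorem \ref{t.Gabrielov} applies.
\end{proof}

\begin{prop}\label{p.moving}
Suppose that $\sG$ has a thickening of dimension at least $\codim_XY+\dim S+2$ and that a general algebraic leaf $P$ meets $S$. Then
\[
\dim S\geq\dim(P\cap S)+\rank\sQ.
\]
\end{prop}

\begin{proof}
Choose a component $\Gamma_S$ of $\Gamma\cap(B\times S)$ which dominates $B$ with general fibres of dimension $\dim(P\cap S)$. Take a resolution $\widetilde Y\to\Gamma$ containing a prime divisor $D$ that maps onto $\Gamma_S$. Write $\nu\colon\widetilde Y\to Y$ and $\widetilde\pi\colon\widetilde Y\to B$ for the projections.

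Let $a\in D$ be very general, with image $(b,o)\in\Gamma_S$, and let $N$ be the plaque of $\sQ$ through $b$. The maps $D\to\Gamma_S\to B$ are submersions at these points. So the pulled-back foliation is regular at $a$, with plaque $M=\widetilde\pi^{-1}(N)$ near $a$. Near $a$ the map $\nu$ is an open embedding into $U$ away from $D$. By Lemma \ref{l.closure}, $\nu(M)$ lies in an irreducible analytic set $V$ of dimension $p$, closed in a neighbourhood of $o$. By analytic continuation $V\cap U$ is tangent to $\sG$.

The strict transform $\widetilde V$ of $V$ has pure dimension $p$, contains $M$ and is tangent to the pulled-back foliation. Hence it coincides with $M$ near $a$. The set $\widetilde V\cap\nu^{-1}(o)$ is compact and analytic, so it is algebraic by Chow's theorem. Its components through $a$ map to algebraic subvarieties through $b$ tangent to $\sQ$, and therefore map to $b$. It follows that $(b,o)$ is isolated in its fibre under the projection
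\[
\Gamma_S\cap(N\times S)\longrightarrow S.
\]
The source has dimension $\dim(P\cap S)+\rank\sQ$ at this point, which proves the inequality.
\end{proof}

\section{Bounding the dimension of thickenings}\label{s.bounding}

In this section $Y$ is an exceptional subvariety of rank $2r$, and we use the notation of Section \ref{s.Poisson}. Our aim is Theorem \ref{t.criterion}.

\subsection{Invariant measures}

By an \emph{invariant measure} of a regular foliation on $U$ we mean a non-zero positive linear functional $T$ on the compactly supported smooth leafwise forms of top degree, such that $T(d\beta)=0$ for every compactly supported leafwise form $\beta$. The following lemma is a variant of a result of \cite[\S4.2]{DPPT26}, and we include a direct proof.

\begin{lem}\label{l.no-measure}
Neither $\sF$ nor any admissible foliation has an invariant measure.
\end{lem}

\begin{proof}
If $T$ is an invariant measure of an admissible foliation of rank $2r+j$, then $\beta\mapsto T(i^{j^2}\Psi\wedge\overline\Psi\wedge\beta)$ is an invariant measure of $\sF$. So suppose that $T$ is an invariant measure of $\sF$.

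Apply \eqref{e.xi} to the metric $h_c$ and consider the global $(0,1)$-form $\phi=\sum\xi(x_a)e_a$. We have
\[
\db\phi=\sum_{a,b}\{x_a,x_b\}\,e_a\wedge e_b.
\]
In Darboux coordinates on a leaf, this shows that $\eta_c^{2r}$ is a constant multiple of
\[
\omega^r\wedge(\db\phi)^r=d\big(\omega^r\wedge\phi\wedge(\db\phi)^{r-1}\big).
\]
Outside $U_{c-2}$ the forms $e_a$ span a space of dimension at most $2r-2$ at each point. Hence $\phi\wedge(\db\phi)^{r-1}$ has compact support, and $T(\eta_c^{2r})=0$. As $\eta_c$ is semipositive, and positive on $U_c$, letting $c\to-\infty$ gives $T=0$, a contradiction.
\end{proof}

In the next proof, Step 2 is a form of the $L^{2/m}$ iteration of Berndtsson and P\u{a}un \cite{BP10}. Step 3 is a weighted form of Plante's construction of invariant measures \cite{Pla75}.

\begin{prop}\label{p.meets}
Let $\sG$ be either $\sF$ or an admissible foliation. Then a general algebraic leaf of $\sG$ meets $S$.
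\end{prop}

\begin{proof}
Assume the contrary. We shall contradict Lemma \ref{l.no-measure} by constructing an invariant measure. If $\sQ=0$, integration over a compact leaf is one. So we assume $\sQ\neq0$ and take $B^\circ$ as in Lemma \ref{l.proper}.

Put $p=\rank\sG$. The trivialisation of $K_\sG^{\otimes2}$ gives a flat metric on $K_\sG$ and a leafwise volume form $dV$. Fix a complete K\"ahler metric on the quasi-projective manifold $U$. It induces a complete K\"ahler metric on every leaf.

\smallskip\noindent\emph{Step 1. A singular weight with small curvature.}
Let $A$ be an ample line bundle on $B$, and let $A_U$ be the extension of $\pi^*A$ to a line bundle on $U$. Fix a positive power $L'$ of $L$, with curvature $\eta'$, such that $K_\sG\otimes L'$ and $L'\otimes A_U^{-1}$ are globally generated on $U$. Let $g_1,\dots,g_k$ generate the latter.

Given $0<\varepsilon<1/4$, take $N$ and $\Delta$ from Lemma \ref{l.isolate}, with non-klt point $b$. Write $\Delta=\frac1m\operatorname{div}(\tau)$, where $\tau\in H^0(B,A^l)$ and $l\leq\varepsilon m$, and put
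\[
\psi=\frac1m\log\sum_i|\pi^*\tau\cdot g_i^{\,l}|^2.
\]
Then $i\partial\db\psi\geq-\varepsilon\eta'$. Since $\codim_YS\geq2$, the sections $\pi^*\tau\cdot g_i^{\,l}$ of $L'^{\,l}$ extend to the normalisation of $Y$. So we may subtract a constant and assume $\psi\leq0$.

Let $M$ be the leaf containing $P=P_b$. In the open subset $\pi^{-1}(N)$ of $M$, the function $e^{-\psi}$ fails to be locally integrable exactly along the compact manifold $P$. Choose a smooth function $\kappa$ with compact support in $\pi^{-1}(N)$ and equal to $1$ near $P$.

\smallskip\noindent\emph{Step 2. An integrable function on the leaf.}
We use the following theorem \cite[Th\'eor\`eme 5.1]{Dem82}. On a $p$-fold admitting a complete K\"ahler metric, let a line bundle have a singular metric with curvature at least $\varepsilon\eta'$, where $\eta'$ is K\"ahler. Then every $\db$-closed $(p,1)$-form with values in it which is $L^2$ with respect to $\eta'$ is the $\db$ of an $L^2$ form.

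Take a section $s_0$ of $K_\sG\otimes L'$ with $s_0|_P\neq0$, and solve $\db w=\db(\kappa s_0)$ on $M$ with weight $e^{-\psi}$. Then $w$ vanishes on $P$. Thus $s=\kappa s_0-w$ is a holomorphic section of $K_M\otimes L'$ satisfying
\begin{equation}\label{e.theta}
s|_P\neq0,\qquad\int_M|s|^{2\theta}\,dV<\infty
\end{equation}
with $\theta=1$.

Suppose that $(s,\theta)$ satisfies \eqref{e.theta}, and put $\gamma=1-2\varepsilon$. With the weight $|s|^{-2\gamma}e^{-\psi}$, the curvature of $L'$ is at least $\varepsilon\eta'$ and the form $s\,\db\kappa$ is $L^2$. Solve $\db w=\db(\kappa s)$ and put $s'=\kappa s-w$. Again $w$ vanishes on $P$, and since $\psi\leq0$ we have $\int_M|s'|^2|s|^{-2\gamma}dV<\infty$. For $\theta'=\theta/(\theta+\gamma)$, H\"older's inequality gives
\[
\int_M|s'|^{2\theta'}dV\leq\Big(\int_M|s'|^2|s|^{-2\gamma}dV\Big)^{\theta'}\Big(\int_M|s|^{2\theta}dV\Big)^{1-\theta'}.
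\]
So $(s',\theta')$ satisfies \eqref{e.theta}. The iterates of $\theta\mapsto\theta'$ converge to $2\varepsilon$, and we can achieve \eqref{e.theta} with $\theta\leq3\varepsilon$.

\smallskip\noindent\emph{Step 3. Passing to the limit.}
Put $f=|s|^{2\theta}$, so that $i\partial\db\log f\geq-3\varepsilon\eta'$. By Lemma \ref{l.mass} we may rescale $s$ so that $\int_{M\cap U_0}f\eta^p=1$. The same lemma then bounds $\int_{M\cap U_c}f\eta^p$ for each $c$, independently of $\varepsilon$.

The form $\Theta=\eta_c^{p-1}$ is closed and semipositive, and it is supported in $U_{c-2}$ because $p\geq2r$. For a real test function $\vartheta$ on $M$, multiply the curvature inequality by $\vartheta^2f\Theta$ and integrate by parts. With the Cauchy--Schwarz inequality this gives
\[
\int_M\vartheta^2\,\frac{i\partial f\wedge\db f}{f}\wedge\Theta\leq6\varepsilon\int_M\vartheta^2f\,\eta'\wedge\Theta+4\int_Mf\,i\partial\vartheta\wedge\db\vartheta\wedge\Theta.
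\]
To justify this at the zeros of $s$, one first replaces $f$ by $(|s|^2+\delta)^\theta$ and lets $\delta\to0$.

As $M$ is complete, we can let $\vartheta\to1$ with $|d\vartheta|\to0$ uniformly. The last term then tends to zero, since $f$ is integrable on $M\cap U_{c-2}$. Hence $\int_{M\cap U_c}f^{-1}|df|^2\eta^p\leq C_c\,\varepsilon$. For every compactly supported leafwise $(2p-1)$-form $\beta$ we deduce
\[
\Big|\int_Mf\,d\beta\Big|=\Big|\int_Mdf\wedge\beta\Big|\leq C_\beta\sqrt\varepsilon.
\]
The positive functionals $\alpha\mapsto\int_Mf\alpha$ have locally bounded mass, and mass one on the compact set $U_0$. A weak limit of them as $\varepsilon\to0$ is an invariant measure.
\end{proof}

\subsection{The boundary of a general algebraic leaf}

\begin{prop}\label{p.Hodge}
Let $\sG$ be an admissible foliation of rank $2r+j$ and let $P$ be a general algebraic leaf of $\sG$. Then $\dim(P\cap S)\geq\dim P-j-1$.
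\end{prop}

\begin{proof}
The field $\xi$ attached by \eqref{e.xi} to the fixed metric on $L$ is tangent to $\sG$. The leafwise $(j+1,0)$-form $\Omega=\iota_\xi(\Psi\wedge\omega)$ satisfies
\begin{equation}\label{e.Omega}
\db\Omega=\gamma\,\eta\wedge\Psi
\end{equation}
for a non-zero constant $\gamma$, because $\iota_{H_{x_a}}(\Psi\wedge\omega)=\pm\Psi\wedge dx_a$.

The set $P\cap S$ is non-empty by Proposition \ref{p.meets}. Suppose that it has codimension at least $j+2$ in $P=P_b$. Let $k\leq j$ be the generic rank of $T_P\to\sG/\sF$. Choose a general submanifold germ $B'$ of dimension $j-k$ through $b$ in the plaque of $\sQ$, with coordinates $t_1,\dots,t_{j-k}$.

Take a resolution of $\Gamma$, restrict it over $B'$, and intersect with the pull-backs of $\dim P-k-1$ general very ample divisors on $Y$. After shrinking $B'$, we obtain a smooth projective family $\mathcal W\to B'$ of $(k+1)$-folds whose image in $Y$ avoids $S$. The map $\mathcal W\to U$ is tangent to $\sG$. By our general choices, $T_{\mathcal W}\to\sG/\sF$ is generically surjective along the central fibre $W$, and it has rank at most $k$ on the relative tangent bundle.

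Since $\dim\mathcal W=j+1$, we can write
\[
\Psi|_{\mathcal W}=dt_1\wedge\dots\wedge dt_{j-k}\wedge\alpha,\qquad
\Omega|_{\mathcal W}=dt_1\wedge\dots\wedge dt_{j-k}\wedge\beta
\]
with relative forms $\alpha$ and $\beta$. After passing to an \'etale cover of degree at most two to fix the sign, $\alpha|_W$ is a non-zero holomorphic $k$-form, and hence closed. By \eqref{e.Omega} we have $d\beta=\db\beta=\pm\gamma\,\eta\wedge\alpha$ on $W$. Stokes' theorem gives $\int_W\eta\wedge\alpha\wedge\overline\alpha=0$. This is impossible, because $\eta$ is semipositive on $W$ and positive on a dense open subset.
\end{proof}

\begin{thm}\label{t.criterion}
Every thickening of an admissible foliation has dimension less than $2r+\codim_XY$.
\end{thm}

\begin{proof}
Suppose that an admissible foliation of rank $2r+j$ has a thickening of dimension at least $2r+\codim_XY$. Since $\dim S\leq2r-2$, Propositions \ref{p.meets}, \ref{p.moving} and \ref{p.Hodge} give
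\[
\dim S\geq\dim(P\cap S)+\rank\sQ\geq(\dim P-j-1)+(2r+j-\dim P)=2r-1,
\]
a contradiction.
\end{proof}

\section{Exceptional subvarieties with small codimension or small rank}\label{s.proofs}

\subsection{Codimension at most two}

\begin{prop}\label{p.codim}
An exceptional subvariety has codimension at least three.
\end{prop}

Let $Y$ be exceptional of rank $2r$. Theorem \ref{t.criterion}, applied to the formal leaves of $\sG_1$, gives $\codim_XY\geq2$. Assume that $\codim_XY=2$. It is enough to construct an admissible foliation with a thickening of dimension at least $2r+2$.

\subsubsection{Step 1. The normal weights}

For $y\in U$, the kernel $\fg_y\subset T_y^*X$ of $\sigma_y$ is a Lie algebra with bracket $[df,dg]=d\{f,g\}$. Let $I$ be the ideal of $Y$ and let $\fn=I/I^2$ be the conormal bundle of $U$. Since $\sigma$ has constant rank on $U$, we have an exact sequence of bundles of Lie algebras
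\[
0\longrightarrow\fn\longrightarrow\fg\longrightarrow\sN^*\longrightarrow0
\]
with abelian quotient. The divergence of a vector field at a zero is the trace of its linear part. So $\chi$, viewed as a linear form on $\fg$, is $\tr\circ\operatorname{ad}$. It vanishes on $\fn$. Thus the fibres of $\fn$ are unimodular of dimension two, and hence abelian. We obtain a map
\[
\varrho\colon\sN^*\longrightarrow\operatorname{End}(\fn)
\]
whose image consists of commuting endomorphisms. Its weights $\lambda_1,\lambda_2\in\sN$ satisfy $\lambda_1+\lambda_2=\chi$. Put $\lambda=\lambda_1-\lambda_2$. Then $\lambda^2=2\tr(\varrho^2)-(\tr\varrho)^2$ is a regular section of $\operatorname{Sym}^2\sN$ preserved by the flows.

Suppose that $\chi\wedge\lambda$ is not identically zero. By \eqref{e.minimal} it has no zeros, so $\lambda$ is locally holomorphic and globally defined up to sign. Invariance under the Hamiltonian flows says that $\lambda$ is a transverse field. Invariance under the modular flows says that it commutes with $\chi$. So $\chi$ and $\lambda$ define an admissible foliation of rank $2r+2$, and its formal leaves are the required thickening.

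We may therefore assume that $\lambda_i=w_i\chi$, with $w_1+w_2=1$. The function $(w_1-w_2)^2$ is regular on $U$, and so it is constant because $\codim_YS\geq2$. Hence the $w_i$ are constants. We number them so that $|w_1|\geq|w_2|$, and in particular $w_1\neq0$.

Let $\sN_1^*=\ker\chi\subset\sN^*$ be the conormal bundle of $\sG_1$. It acts nilpotently on $\fn$. Define $\fn'\subset\fn$ as follows.
\begin{itemize}
\item If $w_1\neq w_2$, then $\fn'$ is the eigenline of weight $\lambda_2$.
\item If $w_1=w_2$, then $\fn'=\varrho(\sN_1^*)\fn$.
\end{itemize}
In both cases $\fn'$ is preserved by the flows. By \eqref{e.minimal} it is an algebraic subbundle, of rank at most one. The bundle $\sN_1^*$ acts trivially on $\fn/\fn'$, and the only weight on this quotient is $w_1\chi$.

\subsubsection{Step 2. A formal Poisson submanifold}

We work analytically near a point of $U$, with $\widehat\sO=\varprojlim\sO_X/I^k$. Choose a function $t$ whose restriction to $Y$ is a first integral of $\sF$ with $\chi(t)=1$. The derivation $H_t$ is zero on $\sO_Y$. On $I^k/I^{k+1}=\operatorname{Sym}^k\fn$ it is $\sO_Y$-linear, and its eigenvalues are the sums of $k$ of the constants $w_i$. Hence $\widehat\sO$ is the completed direct sum of the generalised eigenspaces $\widehat\sO_w$ of $H_t$. We say that elements of $\widehat\sO_w$ have \emph{weight} $w$. Both the product and the bracket add weights.

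\begin{claim}\label{c.ideal}
If $\fn'\neq0$, there is a unique Poisson ideal $J\subset\widehat\sO$ generated by an element of $I\widehat\sO$ whose class in $\fn$ generates $\fn'$.
\end{claim}

\begin{proof}
Lift coordinates on $Y$ to functions $f_a$ of weight zero. We shall choose generators $z_1,z_2$ of $I\widehat\sO$ of weights $w_1,w_2$, with $z_2$ generating $\fn'$. To see that $J=(z_2)$ is Poisson, it suffices to check that it contains $\{f_a,z_2\}$ and $\{z_1,z_2\}$.

Suppose that $w_1\neq w_2$, and take any such $z_1,z_2$. Then $w_2\neq kw_1$ for all integers $k\geq1$. Modulo $z_2$, the ideal $I^l$ has only the weights $kw_1$ with $k\geq l$. Now $\{f_a,z_2\}$ lies in $I$ and has weight $w_2$. Since $\fn$ is abelian, $\{z_1,z_2\}$ lies in $I^2$, and it has weight $w_1+w_2$. So both vanish modulo $z_2$.

Suppose that $w_1=w_2=1/2$. Then $\widehat\sO_{k/2}\cong\operatorname{Sym}^k\fn$. Choose a function $g$ of weight zero lifting a first integral of $\sG_1$, such that $\varrho(dg)$ is non-zero at the given point. The derivation $H_g$ kills $\widehat\sO_0$. We can choose $z_1,z_2$ with $H_gz_1=z_2$ and $H_gz_2=0$. As $\fn'$ is preserved by the Hamiltonian flows, $\{f_a,z_2\}\in J$. By the Jacobi identity $H_g\{z_1,z_2\}=0$, and the kernel of $H_g$ on $\widehat\sO_1$ is $\widehat\sO_0z_2^2$. So $\{z_1,z_2\}\in J$.

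Let $J'$ be another ideal with the stated properties. It is stable under $H_t$, so it is generated by the component of weight $w_2$ of its generator. In either case, an element of $I\widehat\sO$ of weight $w_2$ whose class lies in $\fn'$ belongs to $J$. Hence $J'=J$.
\end{proof}

If $\fn'=0$, put $J=0$. By uniqueness, $J$ defines a formal Poisson submanifold $\mathfrak Y$ along the whole of $U$. It contains $U$ with conormal bundle $\fn/\fn'\neq0$.

\subsubsection{Step 3. Construction of the thickening}

The ideal of $U$ in $\mathfrak Y$ has only the non-zero weights $kw_1$, $k\geq1$. So each local first integral $g$ of $\sG_1$ has a unique lift $\widetilde g$ of weight zero to $\mathfrak Y$. We claim that $\widetilde g$ is a Casimir function, that is, its bracket with every function is zero.

If $f$ has weight zero, then $\{\widetilde g,f\}$ has weight zero and vanishes on $U$, so it is zero. The functions of weight $w_1$ form a copy of $\fn/\fn'$, on which $\{\widetilde g,\cdot\}$ acts as $\varrho(dg)=0$. Functions of these two weights provide formal coordinates on $\mathfrak Y$, which proves the claim. A Casimir function has weight zero for every choice of $t$, so $\widetilde g$ is independent of $t$.

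By uniqueness, the lift of a holomorphic function of first integrals is the same function of their lifts. Thus the functions $\widetilde g$ define a regular foliation on $\mathfrak Y$, transverse to $U$ and inducing $\sG_1$ on it. Let $\widehat V_y$ be its formal leaf at $y\in U$. The conormal space of $\widehat V_y$ at $y$ is the preimage in $\fg_y$ of the centre of $\fg_y/\fn'_y$. Indeed, this centre contains the differentials $d\widetilde g$, and it maps injectively to $\sN^*_{1,y}$ because $w_1\neq0$. So the tangent spaces of the $\widehat V_y$ form an algebraic subbundle.

We have obtained a thickening of $\sG_1$ of dimension
\[
2r+1+\rank(\fn/\fn')\geq2r+2.
\]
This contradicts Theorem \ref{t.criterion} and proves Proposition \ref{p.codim}.\qed

\subsection{Rank two}

\begin{prop}\label{p.rank-two}
There is no exceptional subvariety of rank two.
\end{prop}

\begin{proof}
Let $Y$ be one, so that $S$ is finite. Let $\pi\colon Y\dashrightarrow B$ be the algebraic part of $\sF$. By Proposition \ref{p.meets}, the general algebraic leaves $P_b$ all pass through some point $o\in S$. In particular they have positive dimension. They are not surfaces, since integration over $P_b\cap U$ would then be an invariant measure of $\sF$. So they are curves, and $\sQ$ has rank one. Let $Z$ be an algebraic modular vector field near $o$. It vanishes at $o$ because $S$ is invariant.

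\smallskip\noindent\emph{Step 1. A divisor over $o$ on which $Z$ acts.}
The divisor $B\times\{o\}\subset\Gamma$ gives a prime divisor $E$ over $Y$ which has centre $o$ and dominates $B$. We use functorial resolution \cite[Theorem 3.36]{Kol07}. It is an isomorphism over the smooth locus, and its centres are preserved by local automorphisms. Let $Y_0\to Y$ be this resolution, so that $Z$ lifts to $Y_0$.

Suppose that $Y_i$ has been constructed. Let $C_i$ be the centre of $E$ on $Y_i$, and let $D_i$ be the smallest closed subset of the fibre over $o$ which contains $C_i$ and is preserved by $Z$. By minimality, $D_i$ is irreducible and smooth at the generic point of $C_i$. If $D_i$ is not a divisor, let $Y_{i+1}$ be the resolution of the blow-up of $D_i$. The field $Z$ lifts again, and the discrepancy of $E$ drops by at least one. Discrepancies over smooth varieties are non-negative, so we reach a model $\widetilde Y$ on which $D=D_i$ is a divisor. Write $C=C_i$.

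The singular set of the foliation induced by $\sF$ on $\widetilde Y$ has codimension at least two and is preserved by $Z$. By minimality of $D$, it does not contain $C$. Suppose that $C\neq D$. Then $\dim C<\dim B$, so the strict transforms of a positive-dimensional algebraic family of curves $P_b$ pass through a very general point of $C$. They all lie in the leaf through that point, contradicting the pure transcendence of $\sQ$. Hence $C=D$, and $D\dashrightarrow B$ is dominant and generically finite.

Let $\sQ_D$ be the pull-back of $\sQ$ to $D$. The field $\chi$ descends to a rational transverse field of $\sQ$, whose pull-back to $D$ is the class of $Z|_D$. Thus $Z|_D$ preserves $\sQ_D$ and is not tangent to it.

\smallskip\noindent\emph{Step 2. A multivalued transverse field.}
The map $\widetilde Y\to Y$ is a composition of blow-ups whose centres are preserved by $Z$. So $Z|_D$ lifts to an ample line bundle on $D$. The Zariski closure of its flow is therefore a connected commutative linear algebraic group, that is, a product of copies of $\bG_a$ and $\bG_m$. This group preserves $\sQ_D$. One of its factors $G$ has a generator $w$ which is not tangent to $\sQ_D$.

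Through $D\dashrightarrow B$ and $\pi$, the field $w$ defines a non-zero finitely valued algebraic transverse field of $\sF$ on a dense open subset of $U$. It commutes with $\chi$. Let $V$ be the Zariski closure of its graph in the total space of $\sN$. Then $V$ is preserved by the linearised flows. Its intersection with the zero section is a proper closed subset of $U$ preserved by the flows. By \eqref{e.minimal}, $V$ does not meet the zero section.

\smallskip\noindent\emph{Step 3. Conclusion.}
A general $G$-orbit in $D$ has a coordinate $g$ such that $w(g)=1$ or $w(g)=g$, after rescaling $w$. The curves $P_b$ parametrised by this orbit sweep out a surface in $Y$. Let $\Sigma$ be the normalisation of that surface in the function field of the family. It is a normal projective surface, finite over $Y$, and $g$ is a non-constant rational function on it.

As $S$ is finite, a general point of a polar curve of $g$ maps into $U$. Take a general arc $\gamma(\tau)$ in $\Sigma$ centred at such a point. For small $\tau\neq0$, the image of $\dot\gamma(\tau)$ in $\sN$ is $a(\tau)w(\tau)$, where $w(\tau)\in V$ and $a$ is the derivative of $g\circ\gamma$ or of $\log g\circ\gamma$, respectively. The function $a$ has a pole at $0$, while $\dot\gamma$ is holomorphic. So $w(\tau)$ tends to a point of the zero section, contradicting Step 2.
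\end{proof}

\subsection{Proof of Theorems \ref{t.eight}, \ref{t.corank} and \ref{t.exceptional}}

\begin{proof}[Proof of Theorem \ref{t.exceptional}]
Lemma \ref{l.residue} gives $\dim Y\geq2r+1$. If equality holds, then $\sG_1=T_U$ and integration over $U$ is an invariant measure, contrary to Lemma \ref{l.no-measure}. The other two inequalities are Propositions \ref{p.codim} and \ref{p.rank-two}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.eight} and \ref{t.corank}]
Suppose that the conjecture fails for $k$ on an $n$-dimensional Fano manifold. By Lemma \ref{l.reduction} there is an exceptional subvariety of rank $2r\geq2k+2$. Theorem \ref{t.exceptional} gives $n\geq2r+5$ and $r\geq2$. Hence $n-2k\geq7$ and $n\geq9$.
\end{proof}

\section{Examples and related questions}\label{s.examples}

The dimension bound in Theorem \ref{t.corank} is attained.

\begin{example}
On $\bP^n$ consider $\sigma=\sum_{a<b}c_{ab}\,x_a\partial_{x_a}\wedge x_b\partial_{x_b}$ with general coefficients. Along a torus orbit of dimension $m$ its rank is $2\lfloor m/2\rfloor$. So for $2k<n$, the locus $D_{2k}(\sigma)$ is the union of the coordinate subspaces of dimension $2k+1$.
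\end{example}

Our construction of thickenings uses Poisson submanifolds. The next example shows that in codimension three these can be too small for Theorem \ref{t.criterion}.

\begin{example}\label{ex.three}
On $\bC^5$ with coordinates $(t,y,z_1,z_2,z_3)$, consider the Poisson structure
\[
\partial_t\wedge\big(z_1\partial_{z_1}+z_2\partial_y+z_3\partial_{z_2}\big),
\]
and take its product with a symplectic $\bC^{2r}$. The locus of rank $2r$ is $Y=\{z_1=z_2=z_3=0\}$. The modular vector field is $\pm\partial_t$, so $\sG_1$ is defined on $Y$ by $dy=0$.

The tangent space at the origin of a formal Poisson submanifold is stable under the linear part of $H_t$. On the span of $\partial_y,\partial_{z_2},\partial_{z_3}$ this linear part is a single nilpotent Jordan block, and every non-zero stable subspace of that span contains $\partial_y$. Hence a thickening of $\sG_1$ by Poisson submanifolds has dimension at most $2r+2$, whereas we would need $2r+3$.
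\end{example}

By Theorem \ref{t.exceptional}, a negative answer to the following question would prove Conjecture \ref{c.Bondal} for $n-2k=7$ and in dimension nine.

\begin{question}
Can a Poisson Fano manifold contain an exceptional subvariety of rank $2r$, dimension $2r+2$ and codimension three, for instance one with the local model of Example \ref{ex.three}?
\end{question}

\end{document}
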